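# Spectral inequality and resolvent estimate for fourth-order elliptic operators in the plane: the exponent 2/7

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an arbitrary selfadjoint elliptic operator of order four with smooth coefficients on a bounded $C^1$ domain of the plane, under any coercive boundary conditions. The main example is an inhomogeneous anisotropic plate. We show that sums of eigenfunctions with eigenvalues at most $\mu$ can be observed from any open set with a constant $\exp(C\mu^\theta)$, for every $\theta>2/7$. We prove the corresponding resolvent estimate, and we deduce null-controllability and logarithmic stabilization. The exponent $2/7$ is optimal: we construct one smooth operator for which both estimates fail for every $\theta<2/7$. In particular, the exponent $1/4$ known for the bi-Laplace operator does not extend to general operators. The upper bounds rest on a Carleman estimate that allows complex roots of variable multiplicity and a spectral parameter of size almost $\tau^{7/2}$.

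## 1. Introduction

Let $\omega$ be a nonempty open subset of a compact connected Riemannian manifold $\Omega$ with boundary. A sum $u$ of Dirichlet eigenfunctions of $-\Delta$ with eigenvalues at most $\mu$ satisfies
$$\|u\|_{L^2(\Omega)}\le Ce^{C\mu^{1/2}}\|u\|_{L^2(\omega)}.$$
This spectral inequality [LR, LZ, JL] gives the null-controllability of the heat equation. Le Rousseau and Robbiano proved its fourth-order counterpart.

**Theorem 1.1** ([LRR]). *A sum $u$ of eigenfunctions of the clamped bi-Laplace operator with eigenvalues at most $\mu$ satisfies $\|u\|_{L^2(\Omega)}\le Ce^{C\mu^{1/4}}\|u\|_{L^2(\omega)}$.*

They also obtained a resolvent bound $e^{C|\sigma|^{1/2}}$ for the damped plate equation, and an energy decay of order $(\log t)^{-4}$. Other boundary conditions were later treated by Le Rousseau and Zongo [LRZ] and by Zongo and Robbiano [ZR]. These works use that the operator is the square of a Laplace operator. General higher-order operators have been treated when the coefficients and the boundary are analytic [AE, EMZ].

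The operator of an inhomogeneous anisotropic Kirchhoff–Love plate is not a square. In general, its symbol is not even a product of two smooth quadratic forms. It is natural to ask whether such an operator satisfies a spectral inequality, and whether the constant is still the exponential of the frequency $\mu^{1/4}$. We show that the first answer is yes and the second is no, and we find the correct exponent.

From now on, $\Omega$ is a bounded connected open subset of $\mathbb R^2$ with $C^1$ boundary, and
$$P=\sum_{|\alpha|\le4}a_\alpha(x)D^\alpha,\qquad D=-i\partial,$$
is formally selfadjoint, with smooth coefficients in a neighborhood of $\overline\Omega$. Its principal symbol satisfies $p(x,\xi)\ge c|\xi|^4$ with $c>0$. We call *coercive realization* of $P$ a selfadjoint operator $A$ on $L^2(\Omega)$ such that $D(A)\subset H^2(\Omega)$ and
$$Au=Pu\ \text{ in }\mathscr D'(\Omega),\qquad \|u\|_{H^2(\Omega)}^2\le C(Au,u)+C'\|u\|_{L^2(\Omega)}^2,\qquad u\in D(A).\tag{1.1}$$
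By the Gårding inequality, clamped conditions always give such a realization. So does the plate energy
$$\int_\Omega \mathbf C(x)\nabla^2u:\nabla^2\bar u+\mathbf N(x)\nabla u\cdot\nabla\bar u+V(x)|u|^2,$$
with smooth real symmetric coefficients and $\mathbf C$ positive definite, on any closed space between $H^2_0(\Omega)$ and $H^2(\Omega)$. This covers hinged, free and mixed conditions.

The operator $A$ is bounded below and has a compact resolvent. We denote by $E_\mu$ the span of its eigenfunctions with eigenvalues at most $\mu$.

**Theorem 1.2** (Spectral inequality). *Let $A$ be a coercive realization of $P$, let $\omega\subset\Omega$ be open and nonempty, and let $\theta>2/7$. There exists $C>0$ such that*
$$\|u\|_{L^2(\Omega)}\le Ce^{C\mu^\theta}\|u\|_{L^2(\omega)},\qquad \mu\ge0,\quad u\in E_\mu.\tag{1.2}$$

**Theorem 1.3** (Resolvent estimate). *Under the same assumptions, there exists $C>0$ such that*
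$$\|u\|_{L^2(\Omega)}\le Ce^{C\mu^\theta}\big(\|(A-\mu)u\|_{L^2(\Omega)}+\|u\|_{L^2(\omega)}\big),\qquad\mu\ge0,\quad u\in D(A).\tag{1.3}$$

**Theorem 1.4** (Optimality). *Let $\mathbb D\Subset\Omega$ be an open disc. There exist an operator $P$ as above, with real coefficients and equal to $\Delta^2$ outside $\mathbb D$, numbers $\mu_n\to+\infty$, and functions $u_n\in C_c^\infty(\mathbb D)$, such that*
$$\|u_n\|_{L^2}=1,\qquad \|(P-\mu_n)u_n\|_{L^2}\le\varepsilon_n:=\exp\big(-\mu_n^{2/7-1/n}\big),\qquad n\ge4.\tag{1.4}$$
*If $\omega\cap\mathbb D=\emptyset$, then (1.2) and (1.3) fail for every $\theta<2/7$ and every coercive realization of $P$.*

It follows that $\partial_t+A$ is null-controllable from any open set in any time $T$. The cost is $\exp(CT^{-\nu})$ for every $\nu>2/5$ (Corollary 4.2). For the damped plate equation, the energy of strong solutions decays like $(\log t)^{-\nu}$ for every $\nu<7/2$ (Corollary 5.1). Both thresholds are optimal.

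The example of Theorem 1.4 can be placed in a chart of any surface. A spectral inequality with exponent $1/\text{order}$ for general elliptic operators, such as the one announced in [Ca], therefore needs further hypotheses.

### 1.1. On Carleman estimates with double roots

Inequality (1.2) quantifies unique continuation, which is delicate beyond the second order. In three variables, Pliś [Pl] found a fourth-order elliptic equation with real smooth coefficients that has a compactly supported solution. This is why we work in the plane.

In two variables, the complex roots of $p$ are at most double, but they need not be smooth where they meet. Watanabe [Wa] proved a qualitative unique continuation theorem in the presence of such roots. Morassi, Rosset and Vessella [MRV] proved three-sphere inequalities for plates under a dichotomy condition: the roots are simple everywhere or double everywhere. We make no assumption on the roots.

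At a double root, a Carleman estimate loses at least one derivative [LRR]. The best one can expect is
$$\tau^3\|e^{\tau\varphi}v\|\lesssim\|e^{\tau\varphi}Pv\|.$$
Treating $\mu$ as a perturbation would then require $\tau\gtrsim\mu^{1/3}$. We prove this estimate for $P-z$, with one weight for all complex $z$ such that $|z|\le\tau^{\kappa}$, where $\kappa<7/2$ is arbitrary. This is the origin of the exponent $2/7$.

### 1.2. Outline of the proofs

Section 2 contains the Carleman estimate. The weight is a small rough perturbation of a smooth function, with a large Hessian where the roots vary quickly. On small discs adapted to this Hessian, we replace $P-z$ by a product of four first-order factors with constant coefficients. The parameter $z$ is absorbed in a shift of the roots.

Freezing coefficients and patching with the operators $P^{(\alpha)}$ goes back to Hörmander [H]. The radii of our discs are defined as in Christ [Ch]. Lemma 2.2 is in the spirit of the estimates on roots of smooth functions in [CJS].

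In Section 3 we reach the boundary without a boundary Carleman estimate. Coercivity prevents concentration in a layer of width $c\mu^{-1/4}$, and a chain of growing discs connects the edge of this layer to the interior. In Section 4, a sum of eigenfunctions $u$ is treated through the sequence $(A^ku)_k$, on which $P$ acts as a shift. Section 5 gives the resolvent estimate.

Section 6 proves Theorem 1.4. The equation $(\Delta^2+b(s)\partial_x^4)u=\mu u$ has solutions $f(s)e^{ikx}$ that decay in $s$ at the approximate rate
$$k\big(1+\sqrt{\mu/k^4-b(s)}\big)^{1/2}.$$
When the inner square root is small enough, this rate is a *decreasing* function of $k$. As $b$ decreases to zero, a solution can thus pass to higher and higher frequencies, almost up to $k=\mu^{2/7}$. Successive modes are glued in the manner of Pliś [Pl] and Meshkov [Me].

### 1.3. Some perspectives

We do not decide whether (1.2) and (1.3) hold at $\theta=2/7$. Domains with corners are not covered either.

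### 1.4. Notation

We write $\|\cdot\|_G$ for the norm of $L^2(G)$, and omit $G$ when it is the whole domain. The notation $X\lesssim Y$ means $X\le CY$, and $X\asymp Y$ means $X\lesssim Y\lesssim X$. The operator with symbol $\partial_\zeta^\alpha R(x,\zeta)$ is denoted by $R^{(\alpha)}$. Finally, $M$ is the uncentered Hardy–Littlewood maximal operator on discs.

## 2. Estimate away from boundaries

### 2.1. Root properties and statement of the Carleman estimate

The real quartic $\rho\mapsto p(x,1,\rho)$ has no real root. Write its two roots in the upper half-plane as $a(x)\pm\sqrt{b(x)}$. Their power sums are given by contour integrals, so $a$ and $b$ are smooth. With $p_*(x)=p(x,0,1)$, we have
$$p=p_*q_1q_2,\qquad q_1=(\zeta_2-a\zeta_1)^2-b\zeta_1^2,\qquad q_2=(\zeta_2-\bar a\zeta_1)^2-\bar b\zeta_1^2.\tag{2.1}$$
Fix a compact convex set $\mathcal K\subset\{\operatorname{Im}\rho>0\}$ whose interior contains these roots for all $x\in\overline\Omega$. Set
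$$\Delta_\rho=(\partial_2-\operatorname{Re}\rho\,\partial_1)^2+(\operatorname{Im}\rho\,\partial_1)^2=\Delta_{\bar\rho},$$
$$W=\{1/8<|x|<1\},\qquad W'=\{1/16<|x|<3/2\},\qquad S=(-2,2)^2.$$
Let $\varphi_0(x)=|x|^{-m}$, where $m\ge8$ is so large that $\Delta_\rho\varphi_0\ge c>0$ on $W'$ for all $\rho\in\mathcal K$.

For $y\in\overline\Omega$ and small $h>0$, we consider on $S$ the rescaled operator $P_{y,h}=h^4P(y+hx,h^{-1}D_x)$.

**Theorem 2.1.** *Let $3\le\kappa<7/2$ and $\delta>0$. There exist $h_0,\tau_0,C>0$ with the following property. For $y\in\overline\Omega$, $h\le h_0$ and $\tau\ge\tau_0$, there is a real Lipschitz function $\varphi=\varphi_{y,h,\tau}$, with $|\varphi-\varphi_0|\le\delta$ on $W$, such that*
$$\tau^3\|e^{\tau\varphi}v\|\le C\|e^{\tau\varphi}(P_{y,h}-z)v\|\tag{2.2}$$
*for all $z\in\mathbb C$ with $|z|\le\tau^\kappa$ and all $v\in H^4$ with compact support in $W$.*

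In the rest of this section, $P,p,p_*,a,b$ denote the rescaled objects. All derivatives of positive order of $p_*,a,b$ are $O(h)$, and so are the lower-order coefficients of $P$. Implicit constants depend only on the original operator and on $\kappa$. We fix $\gamma$ such that
$$1/2<\gamma<4-\kappa.$$

### 2.2. Construction of the weight function

Define on $S$
$$F=\begin{cases}|\nabla b|\,|b|^{-1/2}&\text{where }|b|>\tau^{-\gamma},\\ \tau^{1/3}|\nabla b|^{2/3}&\text{where }|b|\le\tau^{-\gamma}.\end{cases}$$
We measure it with the complete norm
$$[g]=\sup_{x'\in S}\Big(\int_S|g(x)|^{3/2}|x-x'|^{-3/4}dx\Big)^{2/3}.$$

**Lemma 2.2.** *We have $[F]\to0$ as $h\to0$ and $\tau\to\infty$, uniformly in $y$.*

*Proof.* Let $g$ be the restriction of $\operatorname{Re}b$ or $\operatorname{Im}b$ to a horizontal or vertical line in $S$. We claim that, for every integer $n\ge1$,
$$\int_{\{|g|\le s\}}|g'|\le C_ns^{1-1/n},\qquad s>0.\tag{2.3}$$
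We may assume $s\le1$. Cut the line into $O(s^{-1/n})$ intervals of length at most $s^{1/n}$. On each of them, a Taylor polynomial $\pi$ of degree $n$ satisfies $|g-\pi|+|g'-\pi'|\le C_ns$. As $\pi$ has at most $n$ intervals of monotonicity, the integral of $|\pi'|$ over $\{|\pi|\le(1+C_n)s\}$ is $O(s)$. Summing gives (2.3).

We have $|g|\le|b|\lesssim1$ and $|g'|\lesssim h$. Decomposing according to the dyadic size $s$ of $|b|$, and taking $n=8$, we get
$$\int_{\{b\ne0\}}|g'|^{3/2}|b|^{-3/4}\lesssim h^{1/2}\sum_{s\text{ dyadic},\ s\lesssim1}s^{1/8}\lesssim h^{1/2}.$$
Taking $n$ so large that $\gamma(1-1/n)>1/2$, we also get
$$\tau^{1/2}\int_{\{|b|\le\tau^{-\gamma}\}}|g'|\le C_n\tau^{1/2-\gamma(1-1/n)}\to0.$$
Thus $F^{3/2}$ is bounded by a sum of four functions, each with uniformly small integrals on all horizontal lines or on all vertical lines. To conclude, we bound $|x-x'|^{-3/4}$ by $|x_j-x_j'|^{-3/4}$, where $x_j$ is the transverse variable, and we integrate in $x_j$. ∎

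**Lemma 2.3.** *There exists $c_1>0$ with the following property. Let $\Lambda\ge1$ and $\delta>0$. For $h$ small and $\tau$ large, there is a real $\psi\in W^{2,3/2}(S)$ with $\|\psi\|_{W^{1,\infty}}\le\delta$ such that $\varphi=\varphi_0+\psi$ and $w=1_S|\nabla^2\psi|$ satisfy*
$$\Lambda F\lesssim1+w,\qquad \Delta_\rho\varphi\gtrsim1+Mw\qquad\text{a.e. in }W',\tag{2.4}$$
*whenever $\rho$ is within distance $c_1$ of one of the numbers $a(0)\pm\sqrt{b(0)}$. The implicit constants do not depend on $\Lambda$ or $\delta$.*

*Proof.* Let $\Gamma$ be the logarithmic fundamental solution of $\Delta_{a(0)}$. For a real function $g$ on $S$, extended by zero, set $\psi_g=\Gamma*g$. Then
$$\|\psi_g\|_{W^{1,\infty}(S)}+\big[M(1_S|\nabla^2\psi_g|)\big]\le C_1[g].$$
The first term is controlled by the Hölder inequality:
$$\int_S\frac{|g(x)|}{|x-x'|}dx\le[g]\Big(\int_S|x-x'|^{-3/2}dx\Big)^{1/3}.$$
For the second term, $|x-x'|^{-3/4}$ is a Muckenhoupt $A_1$ weight, uniformly in $x'$. Hence $M$ and Calderón–Zygmund operators are bounded on the corresponding weighted space $L^{3/2}$ [St, Chapter V]. The constant $C_1$ is uniform for $a(0)\in\mathcal K$.

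Let $\nu=1/(4C_1)$. The map $g\mapsto\Lambda F+2\nu M(1_S|\nabla^2\psi_g|)$ is a contraction of ratio $1/2$. Its fixed point satisfies $[g]\le2\Lambda[F]$, so $\psi=\psi_g$ is small in $W^{1,\infty}$ by Lemma 2.2. Moreover,
$$\Delta_{a(0)}\psi=\Lambda F+2\nu Mw\quad\text{in }S,$$
which gives $\Lambda F\lesssim w$.

There is a constant $c_2>0$ such that $|\rho-a(0)|\le2c_2$ implies $|(\Delta_\rho-\Delta_{a(0)})\psi|\le\nu w$, and hence $\Delta_\rho\psi\ge\nu Mw$. Choose $c_1\le c_2$ so small that the numbers $\rho$ of the statement lie in $\mathcal K$. The lemma follows if $|b(0)|^{1/2}\le c_2$.

If $|b(0)|^{1/2}>c_2$, then $F\lesssim h$ for $h$ small and $\tau$ large. In that case we take $\psi=0$. ∎

### 2.3. Local estimates

Let $K\ge1$ and $\Lambda\ge1$. Take $\varphi$ and $w$ from Lemma 2.3, after reducing $\delta$ so that $\delta\le\frac12\inf_{W'}|\nabla\varphi_0|$. Set $\Phi=\tau\varphi$, and define $r(x)>0$ by
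$$\tau\int_{B(x,r(x))}(1+w)=K.$$
Comparing nested discs shows that $r$ is $1$-Lipschitz. Moreover,
$$\tau r^2\le K.\tag{2.5}$$

In this subsection, $o(1)$ denotes a quantity that, for fixed $K$, becomes arbitrarily small if we choose first $\Lambda$ large, and then $h$ small and $\tau$ large. This is uniform in all other parameters. Implicit constants do not depend on $K$ or $\Lambda$.

Fix $x_0\in\overline W$, and write $r=r(x_0)$ and $B=B(x_0,r)$. For $\tau$ large, $B\subset W'$. By (2.4),
$$\Delta_\rho\Phi\gtrsim Kr^{-2}\quad\text{a.e. in }B\tag{2.6}$$
for the numbers $\rho$ of Lemma 2.3 and their conjugates. Also by (2.4), there is a point $x_1\in B$ such that
$$F(x_1)\lesssim\frac K{\Lambda\tau r^2}=\frac{o(1)}{\tau r^2}.\tag{2.7}$$
Finally, $\int_B|\nabla^2\Phi|\lesssim K$. Let $\eta\in\mathbb R^2$ be the mean of $\nabla\Phi$ over $B$. The Poincaré inequality and the planar embedding $W^{2,1}\subset L^\infty$ give, by scaling,
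$$\operatorname*{osc}_B\,(\Phi(x)-\eta\cdot x)\lesssim K,\qquad\text{with }|\eta|\asymp\tau.\tag{2.8}$$

We write $a_0=a(x_0)$ and $b_0=b(x_0)$.

**Lemma 2.4.** *If $\beta\in\mathbb C$, $|\beta|\le\tau^{-\gamma}/2$, and $\sigma=|b_0+\beta|^{1/2}$, then*
$$\sup_B|b-b_0|\le o(1)\Big(\frac\sigma{\tau r}+\frac1{(\tau r)^2}\Big).$$

*Proof.* Let $X$ be the left-hand side. We have $X\le r|\nabla b(x_1)|+Chr^2$, and $hr^2\le hK^2(\tau r)^{-2}$ by (2.5).

If $|b(x_1)|\le\tau^{-\gamma}$, then (2.7) gives $r|\nabla b(x_1)|\le o(1)(\tau r)^{-2}$.

Otherwise, $|b(x_1)|\le2|b(x_1)+\beta|\le2(\sigma^2+X)$. Then (2.7) gives
$$r|\nabla b(x_1)|\le o(1)(\tau r)^{-1}(\sigma+X^{1/2}),$$
and the Young inequality concludes. ∎

The next lemma removes the spectral parameter. Let $\Pi=\mathbb R^2+i\eta$.

**Lemma 2.5.** *Let $|z|\le\tau^\kappa$. There are linear forms $L_j(\zeta)=\zeta_2-\rho_j\zeta_1$, $1\le j\le4$, where each $\rho_j$ or its conjugate is within $o(1)$ of one of $a(0)\pm\sqrt{b(0)}$, such that*
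$$\tilde p=p_*(x_0)\prod_{j=1}^4L_j\qquad\text{and}\qquad\mathcal N=\prod_{j=1}^4\big(|L_j|+r^{-1}\big)$$
*satisfy, for $x\in B$ and $\zeta\in\Pi$,*
$$\mathcal N(\zeta)\gtrsim\tau^3/K,\qquad|P(x,\zeta)-z-\tilde p(\zeta)|\le o(1)\,\mathcal N(\zeta).\tag{2.9}$$

*Proof.* Let $l_1=\zeta_2-a_0\zeta_1$ and $l_2=\zeta_2-\bar a_0\zeta_1$. Each $l_j$ vanishes at exactly one point $\zeta^{(j)}$ of $\Pi$, and $|l_j(\zeta)|\asymp|\zeta-\zeta^{(j)}|$ on $\Pi$. At $\zeta^{(1)}$ we have $|\zeta|\asymp|\zeta_1|\asymp|l_2|\asymp\tau$, and symmetrically at $\zeta^{(2)}$. We can therefore choose $\beta_1,\beta_2=O(\tau^{\kappa-4})$ so that
$$e(\zeta)=p_*(x_0)\zeta_1^2(\beta_1l_2^2+\beta_2l_1^2)-z$$
vanishes at both points. For $\tau$ large, $|\beta_j|\le\tau^{-\gamma}/2$. Define
$$L_{1,2}=l_1\pm\sqrt{b_0+\beta_1}\,\zeta_1,\qquad L_{3,4}=l_2\pm\sqrt{\bar b_0+\beta_2}\,\zeta_1.$$
The assertion on the $\rho_j$ is clear. By (2.1),
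$$p(x_0,\zeta)-z-\tilde p(\zeta)=e(\zeta)-p_*(x_0)(\beta_1\bar b_0+\beta_2b_0+\beta_1\beta_2)\zeta_1^4.\tag{2.10}$$

If $|\zeta|\ge C\tau$ with $C$ large, then $\mathcal N\gtrsim|\zeta|^4$, while $|P-z-\tilde p|\lesssim(h+\tau^{-\gamma})|\zeta|^4$. We may thus assume $|\zeta|\asymp\tau$.

We have $|L_j|+|L_k|\gtrsim\tau$ for $j\le2<k$. Hence either $|L_3|,|L_4|\gtrsim\tau$ or $|L_1|,|L_2|\gtrsim\tau$. The two cases are symmetric, and we treat the first. Set $\sigma=|b_0+\beta_1|^{1/2}\lesssim1$. Since $\tau\lesssim|l_1|+|\zeta_1|$,
$$|L_1|+|L_2|\ge|l_1|+\sigma|\zeta_1|\gtrsim|l_1|+\sigma\tau.$$
It follows that
$$\mathcal N\gtrsim\tau^2\mathcal M,\qquad\text{where }\ \mathcal M=r^{-1}\big(|l_1|+\sigma\tau+r^{-1}\big)\ge\tau/K.$$

It remains to bound each error by $o(1)\tau^2\mathcal M$. By (2.5) and $\gamma>1/2$,
$$\tau^{1-\gamma}=o(1)r^{-1},\qquad hr\tau=o(1)r^{-1}.\tag{2.11}$$
As $e(\zeta^{(1)})=0$, we have $|e(\zeta)|\lesssim\tau^{3-\gamma}|l_1|$. We also have $|b_0|\lesssim\sigma+\tau^{-\gamma}$. Thus (2.10) is bounded by
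$$C\tau^{3-\gamma}\big(|l_1|+\sigma\tau+\tau^{1-\gamma}\big)=o(1)\tau^2\mathcal M.$$
Next,
$$|p(x,\zeta)-p(x_0,\zeta)|\lesssim\tau^2|q_1(x,\zeta)-q_1(x_0,\zeta)|+hr\tau^2|q_1(x_0,\zeta)|.$$
By (2.11) and Lemma 2.4,
$$|q_1(x,\zeta)-q_1(x_0,\zeta)|\lesssim hr\tau|l_1|+(hr\tau)^2+\tau^2|b(x)-b_0|=o(1)\mathcal M,$$
$$hr|q_1(x_0,\zeta)|\lesssim hr\tau\big(|l_1|+\sigma\tau+\tau^{1-\gamma}\big)=o(1)\mathcal M.$$
Finally, the lower-order terms of $P$ are $O(h\tau^3)=o(1)\tau^2\mathcal M$. ∎

**Proposition 2.6.** *Given $K$, choose $\Lambda$ large, and then $h$ small and $\tau$ large. For $|z|\le\tau^\kappa$ and $v\in C_c^\infty(B)$,*
$$K^{1/2}\sum_{\alpha\ne0}r^{-|\alpha|}\|e^\Phi P^{(\alpha)}v\|\lesssim\|e^\Phi(P-z)v\|,\qquad\tau^3\|e^\Phi v\|\le C_K\|e^\Phi(P-z)v\|.\tag{2.12}$$

*Proof.* Let $X=\partial_2-\operatorname{Re}\rho_j\,\partial_1$, $Y=\operatorname{Im}\rho_j\,\partial_1$, and $V=e^\Phi v$. Then
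$$ie^\Phi L_j(D)v=\big(XV+i(Y\Phi)V\big)-\big(iYV+(X\Phi)V\big).$$
We expand the squared norm and integrate the cross term by parts, which is allowed since $\Phi\in W^{1,\infty}\cap W^{2,1}$. With (2.6), this gives
$$\|e^\Phi L_j(D)v\|^2\ge\int(\Delta_{\rho_j}\Phi)|V|^2\gtrsim Kr^{-2}\|e^\Phi v\|^2.$$
Let $\tilde P=\tilde p(D)$. For $J\subset\{1,2,3,4\}$, let $L^J=\prod_{j\notin J}L_j(D)$. The factors commute, so iteration yields
$$r^{-|J|}\|e^\Phi L^Jv\|\lesssim K^{-|J|/2}\|e^\Phi\tilde Pv\|.\tag{2.13}$$
The operator $\tilde P^{(\alpha)}$ is a linear combination, with bounded coefficients, of the $L^J$ with $|J|=|\alpha|$. Hence
$$r^{-|\alpha|}\|e^\Phi\tilde P^{(\alpha)}v\|\lesssim K^{-1/2}\|e^\Phi\tilde Pv\|,\qquad\alpha\ne0.\tag{2.14}$$

Let now $R$ be a differential operator of order at most four with $|R(x,\zeta)|\le\mathcal N(\zeta)$ on $B\times\Pi$. We claim that
$$r^{-|\alpha|}\|e^\Phi R^{(\alpha)}v\|\le C_K\|e^\Phi\tilde Pv\|\qquad\text{for all }\alpha.\tag{2.15}$$
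We have $\mathcal N(\zeta+\xi)\lesssim\mathcal N(\zeta)$ for real $\xi$ with $|\xi|\le1/r$. By equivalence of norms on polynomials, this gives $r^{-|\alpha|}|\partial_\zeta^\alpha R|\lesssim\mathcal N$. It thus suffices to treat $\alpha=0$.

Equip the $15$-dimensional space of polynomials of degree at most four with the norm $\sup_\Pi|\cdot|/\mathcal N$. In an Auerbach basis, we have $R(x,\zeta)=\sum_{i=1}^{15}R_i(x)e_i(\zeta)$, with $|R_i|\le1$ on $B$ and $|e_i|\le\mathcal N$ on $\Pi$. Expanding the product $\mathcal N$ and using the Plancherel formula, we find
$$\|e^{\eta\cdot x}Rv\|\le15\sum_Jr^{-|J|}\|e^{\eta\cdot x}L^Jv\|.$$
By (2.8), we may replace $e^{\eta\cdot x}$ by $e^\Phi$ at the cost of a factor $e^{CK}$. Then (2.13) gives (2.15).

By (2.9), the operator $R=P-z-\tilde P$ satisfies (2.15) with $o(1)$ in place of $C_K$. With $\alpha=0$, this gives $\|e^\Phi\tilde Pv\|\le2\|e^\Phi(P-z)v\|$. With $\alpha\ne0$ and (2.14), it gives the first estimate in (2.12). The second follows from (2.15) applied to the constant $R=c\tau^3/K$. ∎

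### 2.4. Proof of Theorem 2.1

As $r$ is $1$-Lipschitz, the Vitali argument gives finitely many points $x_i\in\overline W$ such that the discs $B(x_i,r(x_i)/4)$ cover $\overline W$ and the discs $B_i=B(x_i,r(x_i)/2)$ have bounded overlap. We have $r\asymp r(x_i)$ on $B_i$. There are $\chi_i\in C_c^\infty(B_i)$ with $\sum\chi_i=1$ on $W$ and $|\partial^\alpha\chi_i|\le C_\alpha r(x_i)^{-|\alpha|}$. All these constants are absolute.

For $v\in C_c^\infty(W)$, set
$$X=\sum_{\alpha\ne0}\|r(\cdot)^{-|\alpha|}e^\Phi P^{(\alpha)}v\|^2,\qquad Y=\sum_i\|e^\Phi(P-z)(\chi_iv)\|^2.$$
Writing $v=\sum\chi_iv$ and applying (2.12), we obtain $KX\lesssim Y$ and $\tau^6\|e^\Phi v\|^2\le C_KY$. The Leibniz formula gives
$$Y\lesssim\|e^\Phi(P-z)v\|^2+X.$$
We fix $K$ so large that $X$ can be absorbed. We then fix $\Lambda$, $h_0$ and $\tau_0$. This proves (2.2) for smooth $v$, and the general case follows by density. ∎

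## 3. Estimate up to the boundary

### 3.1. Statement

We return to the original operator $P$. Fix $\kappa\in[3,7/2)$. For $\mu\ge1$, set
$$N=\mu^{1/\kappa},\qquad\text{so that }\ \mu^{2/7}\le N\le\mu^{1/3}.$$
We consider a Hilbert space $\mathfrak h$ and an operator $\mathsf T$ on $\mathfrak h$ of one of two types:

- **(a)** $\mathfrak h=\mathbb C$, and $\mathsf T$ is a number of modulus at most $\mu$;
- **(b)** $\mathfrak h=\ell^2(\mathbb N)$, and $(\mathsf TU)_k=t_kU_{k+1}$ for $k\ge0$, where $t_k=\min(N^3\sqrt{k+1},\,2\mu)$.

**Proposition 3.1.** *Let $\omega\subset\Omega$ be open and nonempty, and let $C_*>0$. There exist $C,\mu_0>0$ such that, for $\mu\ge\mu_0$,*
$$\|U\|\le e^{CN}\big(\|U\|_\omega+\|f\|\big)$$
*whenever $U\in H^1(\Omega;\mathfrak h)\cap H^4_{\rm loc}(\Omega;\mathfrak h)$, $f=(P-\mathsf T)U\in L^2(\Omega;\mathfrak h)$, and*
$$\|U\|_{H^1(\Omega)}\le C_*\mu^{1/4}\|U\|.\tag{3.1}$$

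We use the following lemma, proved in Section 3.3. It is important that $C_0$ does not depend on $\delta$.

**Lemma 3.2.** *Let $C_0=8^m+2$ and $\delta\in(0,1/10)$. There exist $h_0,C_\delta>0$ such that, for $U$ and $f$ as above,*
$$\|U\|_{B(y,(1-\delta)h)}\le e^{C_0\tau}\big(\|U\|_{B(y,h/4)}+\|f\|\big)+e^{-\delta\tau}\|U\|,$$
*provided that $B(y,h)\subset\Omega$, $h\le h_0$, and $\tau\ge C_\delta(1+h^{8/7}N)$.*

### 3.2. Proof of Proposition 3.1

Assume $U\ne0$. For $G\subset\Omega$, set
$$n(G)=\log\frac{\|U\|+\|f\|}{\|U\|_G+\|f\|}\in[0,+\infty].$$
We must show that $n(\omega)\lesssim N$.

Suppose that $G'\subset B(y,(1-\delta)h)$ and $G\supset B(y,h/4)$. Lemma 3.2 gives $e^{-n(G')}\le2e^{C_0\tau-n(G)}+e^{-\delta\tau}$. Choosing $\tau=(n(G')+1)/\delta+C_\delta(1+h^{8/7}N)$, we get
$$n(G)\le\frac{2C_0}\delta\,n(G')+C_\delta'(1+h^{8/7}N).\tag{3.2}$$
We now fix $\delta$ so small that $2C_0/\delta\le(3\delta)^{-9/8}$.

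**A starting disc.** Let $d(x)=\operatorname{dist}(x,\partial\Omega)$. Integration along lines transverse to the boundary gives
$$\|U\|_{\{d<s\}}^2\lesssim s\|U\|\,\|U\|_{H^1(\Omega)}.$$
By (3.1), half of the mass of $U$ lies in $\{d\ge c\mu^{-1/4}\}$, for some $c>0$. This set is covered by $O(\mu^{1/2})$ discs $B(y,d(y)/4)$ centered in it. Hence there is a point $y_0$ such that
$$s_0:=d(y_0)\ge c\mu^{-1/4},\qquad n(B(y_0,s_0/4))\lesssim\log\mu.$$

**Moving away from the boundary.** As $\partial\Omega$ is $C^1$, there is $s_*\in(0,\min(1,h_0)]$ such that
$$B(\bar y+s\nu,(1-\delta)s)\subset\Omega,\qquad\bar y\in\partial\Omega,\quad 0<s\le s_*,$$
where $\nu$ is the inner unit normal at $\bar y$. We claim that the compact set $\Omega_*=\{d\ge\delta s_*\}$ satisfies $n(\Omega_*)\lesssim N$. This is clear if $s_0>s_*$.

Otherwise, write $y_0=\bar y+s_0\nu$, where $\bar y$ is a nearest boundary point. As long as $s_i=(3\delta)^{-i}s_0\le s_*$, set
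$$y_i=\bar y+s_i\nu,\qquad G_i=B(y_i,s_i/4).$$
Since $1-9\delta/4\le(1-\delta)^2$, we have $G_{i-1}\subset B(y_i,(1-\delta)^2s_i)$. Applying (3.2) with $h=(1-\delta)s_i$, we find
$$s_i^{-9/8}n(G_i)\le s_{i-1}^{-9/8}n(G_{i-1})+C\big(s_i^{-9/8}+s_i^{1/56}N\big).$$
We sum these inequalities up to the last index $i$. Since $9/32<2/7$, this gives
$$n(G_i)\lesssim\mu^{9/32}\log\mu+N\lesssim N.$$
For this index $s_i>3\delta s_*$, so $G_i\subset\Omega_*$. The claim follows.

**Reaching $\omega$.** As $\Omega$ is connected, we can fix $h\le h_0$ and cover $\Omega_*$ by finitely many discs $B(y,h/4)$, each joined to a disc contained in $\omega$ by a finite chain of such discs. In these chains, $B(y,h)\subset\Omega$ and consecutive centers are at distance at most $h/2$. One disc of the cover satisfies $n\lesssim N$. A bounded number of applications of (3.2) then gives $n(\omega)\lesssim N$. ∎

### 3.3. Proof of Lemma 3.2

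We rescale $B(y,h)$ to the unit disc and take $\varphi$ from Theorem 2.1. For $h\le1$ and $C_\delta\ge2$, the condition on $\tau$ gives
$$2h^4\mu\le\tau^\kappa,\qquad h^4N^3\le(\tau/C_\delta)^3.\tag{3.3}$$
We first show that, for $C_\delta$ large,
$$\tau^3\|e^{\tau\varphi}V\|\le C\|e^{\tau\varphi}(P_{y,h}-h^4\mathsf T)V\|\tag{3.4}$$
for all $\mathfrak h$-valued $V\in H^4$ with compact support in $W$. In case (a), this is Theorem 2.1.

In case (b), take a real $\vartheta\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\vartheta(\cdot-j)^2=1$. For $j\ge1$, set
$$\vartheta_j(k)=\vartheta(\sqrt{k+1}-j),\qquad z_j=h^4\min(N^3j,2\mu).$$
Extend sequences by zero to $k<0$, and let $(\mathsf SV)_k=V_{k+1}$ on $\ell^2(\mathbb Z)$. Fourier series turn $z_j\mathsf S$ into multiplication by complex numbers of modulus $z_j\le\tau^\kappa$. The weight in Theorem 2.1 does not depend on $z$, so
$$\tau^3\|e^{\tau\varphi}\vartheta_jV\|\le C\|e^{\tau\varphi}(P_{y,h}-z_j\mathsf S)\vartheta_jV\|.$$

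For $k\ge0$, the $k$-th component of $(P_{y,h}-z_j\mathsf S)\vartheta_jV-\vartheta_j(P_{y,h}-h^4\mathsf T)V$ is
$$\big(h^4t_k\vartheta_j(k)-z_j\vartheta_j(k+1)\big)V_{k+1}.$$
The coefficient vanishes unless $|\sqrt{k+1}-j|\le2$. In that range it is $O(h^4N^3)$, because $|\vartheta_j(k+1)-\vartheta_j(k)|\lesssim1/j$. The component $k=-1$ occurs only for $j=1$ and is bounded by $h^4N^3|V_0|$. Summing the squares over $j$, we obtain (3.4) with the additional error $Ch^4N^3\|e^{\tau\varphi}V\|$. This error is absorbed by (3.3).

Now apply (3.4) to $\chi U$, where $\chi\in C_c^\infty(W)$ equals $1$ on $\{1/6\le|x|\le1-\delta/2\}$. We have $0\le\varphi\le8^m+1$ on $W$. Since $m\ge8$, we also have
$$\inf_{W\cap\{|x|\le1-\delta\}}\varphi\ \ge\ 2\delta+\sup_{W\cap\{|x|\ge1-\delta/2\}}\varphi.$$
By interior elliptic regularity and (3.3), the norm of $[P_{y,h},\chi]U$ on $\{|x|\le1/6\}$ is at most $C(\tau^4\|U\|_{B(0,1/4)}+\|f\|)$. Its norm on $\{|x|\ge1-\delta/2\}$ is at most $C(\tau^4\|U\|+\|f\|)$. Therefore
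$$\|U\|_{B(0,1-\delta)}\le C\tau e^{(8^m+1)\tau}\big(\|U\|_{B(0,1/4)}+\|f\|\big)+C\tau e^{-2\delta\tau}\|U\|,$$
where $C$ depends on $\delta$. Increasing $C_\delta$ gives the lemma. ∎

## 4. Spectral inequality and application

### 4.1. Spectral inequality

The following lemma, proved below, lets us observe the first powers of $A$.

**Lemma 4.1.** *Let $\omega'\Subset\omega$ be open. For $\mu$ large, $u\in E_\mu$, and integers $0\le k\le n$ with $1\le n\le\mu^{2/5}$,*
$$\|A^ku\|_{\omega'}\le\mu^{4n}\|u\|_\omega+\mu^{-n}\|u\|.$$

*Proof of Theorem 1.2.* Choose $\kappa\in[3,7/2)$ with $1/\kappa<\theta$, and a disc $\omega'\Subset\omega$. Since $E_\mu$ increases with $\mu$, we may assume that $\mu$ is large. Then $\|Av\|\le\mu\|v\|$ on $E_\mu$. By (1.1) and the inequality $\|v\|_{H^1}^2\lesssim\|v\|\,\|v\|_{H^2}$, we also have $\|v\|_{H^1}\lesssim\mu^{1/4}\|v\|$ on $E_\mu$.

For $u\in E_\mu$, set
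$$U_0=u,\qquad U_k=\frac{A^ku}{t_0\cdots t_{k-1}}\in E_\mu.$$
As $\mu^2\le N^7$, we have $t_k=2\mu$ for $k\ge4N$. Hence $\|U_{k+1}\|\le\frac12\|U_k\|$ for those $k$. Thus $U=(U_k)$ is square summable, solves $(P-\mathsf T)U=0$, and satisfies (3.1). Proposition 3.1 gives
$$\|U\|\le e^{CN}\|U\|_{\omega'}.$$

Let $n=\lceil C'N\rceil$ with $C'$ large. The components with $k>n$ have total norm at most $2^{4N+1-n}\|U\|$, and they can be absorbed. Since $t_k\ge1$, Lemma 4.1 gives
$$\|u\|\le\|U\|\le2e^{CN}\sum_{k\le n}\|A^ku\|_{\omega'}\le2(n+1)e^{CN}\big(\mu^{4n}\|u\|_\omega+\mu^{-n}\|u\|\big).$$
The last term is absorbed for $\mu$ large. We obtain $\|u\|\le e^{CN\log\mu}\|u\|_\omega$, which implies (1.2). ∎

*Proof of Lemma 4.1.* Choose $\phi,\chi\in C_c^\infty(\omega;[0,1])$ with $\phi=1$ on $\omega'$ and $\chi=1$ near $\operatorname{supp}\phi$. Since $1+tp(x,\xi)\gtrsim1+t|\xi|^4$, the interior elliptic estimate with a parameter gives
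$$\sum_{j=0}^4t^{j/4}\|w\|_{H^j}\lesssim\|(1+tP)w\|$$
for $t>0$ small and $w\in H^4$ supported in $\operatorname{supp}\chi$. The same estimate holds with $P$ conjugated by $\exp(ct^{-1/4}\phi)$, if $c>0$ is small. Indeed, the additional terms are bounded by $Cc$ times the left-hand side.

For $0<t\le\mu^{-2}$, let $v(t)=(1+tA)^{-1}u$. Then $\|v(t)\|\le2\|u\|$, and $\|[P,\chi]v(t)\|\lesssim\mu\|u\|$ by interior regularity. We apply the conjugated estimate to $\exp(ct^{-1/4}\phi)\chi v(t)$. As $\phi=0$ on the support of the commutator, we get
$$\|v(t)\|_{\omega'}\lesssim\|u\|_\omega+e^{-c\mu^{1/2}}\|u\|.$$

The polynomial $\pi(t)=\sum_{k<5n}(-t)^kA^ku$ satisfies $\|v(t)-\pi(t)\|\le2\mu^{-5n}\|u\|$. For $\mu$ large, $e^{-c\mu^{1/2}}\le\mu^{-5n}$, and so
$$\sup_{0\le t\le\mu^{-2}}\|\pi(t)\|_{\omega'}\lesssim\|u\|_\omega+\mu^{-5n}\|u\|.$$
By the Markov inequality, differentiating a polynomial of degree less than $5n$ multiplies its supremum on $[0,\mu^{-2}]$ by at most $50n^2\mu^2\le\mu^3$. This extends by duality to polynomials with values in $L^2(\omega')$. Hence
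$$\|A^ku\|_{\omega'}\le\|\pi^{(k)}(0)\|_{\omega'}\le C\mu^{3n}\big(\|u\|_\omega+\mu^{-5n}\|u\|\big),$$
which gives the result for $\mu$ large. ∎

### 4.2. A null-controllability result

**Corollary 4.2.** *Let $A$ and $\omega$ be as in Theorem 1.2, and let $\nu>2/5$. There exists $C>0$ such that, for $T\in(0,1]$ and $y_0\in L^2(\Omega)$, there is a control $f$ with*
$$\|f\|_{L^2((0,T)\times\omega)}\le Ce^{CT^{-\nu}}\|y_0\|$$
*for which the solution of $\partial_ty+Ay=1_\omega f$, $y(0)=y_0$, satisfies $y(T)=0$. In the setting of Theorem 1.4, this is false for every $\nu<2/5$.*

*Proof.* By duality, the control cost is the best constant $C_T$ in
$$\|e^{-TA}u\|\le C_T\|e^{-tA}u\|_{L^2((0,T)\times\omega)}.$$
For a nonnegative selfadjoint operator, (1.2) with $0<\theta<1$ implies $C_T\le C\exp(CT^{-\theta/(1-\theta)})$; see [Mi]. Adding a constant to $A$ changes $C_T$ by a bounded factor. As $\theta/(1-\theta)=2/5$ for $\theta=2/7$, the first assertion follows.

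For the second, (1.4) gives $e^{-tA}u_n=e^{-t\mu_n}u_n+O(\varepsilon_n)$ for $t\le1$. Let $\theta_n=2/7-1/n$ and $T=\frac12\mu_n^{\theta_n-1}$, so that $e^{-T\mu_n}=\varepsilon_n^{1/2}$. Since $u_n=0$ on $\omega$, we find
$$C_T\gtrsim\varepsilon_n^{-1/2}=\exp\big(\tfrac12(2T)^{-\theta_n/(1-\theta_n)}\big).\qquad∎$$

## 5. Resolvent estimate and application

### 5.1. Proof of Theorem 1.3

Let $f=(A-\mu)u$. We may assume $\|f\|\le\|u\|$. Then (1.1) and interpolation give $\|u\|_{H^1}\lesssim(1+\mu)^{1/4}\|u\|$. Also, $u\in H^4_{\rm loc}$ by ellipticity. We apply Proposition 3.1 in case (a), with $\mathsf T=\mu$, with the large parameter $\max(\mu,\mu_0)$, and with $1/\kappa<\theta$. ∎

### 5.2. A stabilization result for the plate equation

Assume that $A$ is positive definite. Let $\alpha\in L^\infty(\Omega)$ be nonnegative and bounded below by a positive constant on $\omega$. The equation $\partial_t^2y+Ay+\alpha\partial_ty=0$ is governed by the contraction semigroup $e^{-t\mathcal A}$ on $\mathcal H=D(A^{1/2})\times L^2(\Omega)$, where
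$$\mathcal A=\begin{pmatrix}0&-1\\A&\alpha\end{pmatrix},\qquad D(\mathcal A)=D(A)\times D(A^{1/2}).$$

**Corollary 5.1.** *For $\theta>2/7$ and $\nu<7/2$, there exists $C>0$ such that*
$$\|(i\sigma-\mathcal A)^{-1}\|_{\mathscr L(\mathcal H)}\le Ce^{C|\sigma|^{2\theta}},\qquad\|e^{-t\mathcal A}Y\|_{\mathcal H}^2\le\frac{C\,\|\mathcal AY\|_{\mathcal H}^2}{(\log(2+t))^\nu},$$
*for $\sigma\in\mathbb R$, $t\ge0$ and $Y\in D(\mathcal A)$. In general, the decay estimate fails for $\nu>7/2$.*

*Proof.* If $(i\sigma-\mathcal A)(u,v)=(f_0,f_1)$, then $v=f_0-i\sigma u$ and
$$(A-\sigma^2-i\sigma\alpha)u=f:=(i\sigma-\alpha)f_0-f_1.$$
Pairing with $u$ and taking imaginary parts gives $|\sigma|\,\|\alpha^{1/2}u\|^2\le\|f\|\,\|u\|$. With (1.3), this shows that $i\sigma-\mathcal A$ is injective for $\sigma\ne0$. It is injective for $\sigma=0$ because $A>0$. As $\mathcal A$ has a compact resolvent, $i\sigma-\mathcal A$ is invertible.

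For $|\sigma|\ge1$, (1.3) and the Young inequality give $\|u\|\le e^{C|\sigma|^{2\theta}}\|f\|$. The real part of the pairing controls $\|A^{1/2}u\|$, and the resolvent bound follows.

For a bounded semigroup, such a bound implies $\|e^{-t\mathcal A}\mathcal A^{-1}\|\lesssim(\log(2+t))^{-1/(2\theta)}$; see [BD]. This gives the decay.

For optimality, take the operator of Theorem 1.4 and $\alpha=0$ on $\mathbb D$. Add a constant to make $A$ positive; this shifts the $\mu_n$ by the same constant. With $\sigma=\mu_n^{1/2}$ and $Y=(u_n,i\sigma u_n)$, we have $\|(\mathcal A+i\sigma)Y\|\le\varepsilon_n$. Hence $\|e^{-t\mathcal A}Y\|\ge\|Y\|/2$ at $t=1/\varepsilon_n$, while $\|\mathcal AY\|^2\lesssim\mu_n\|Y\|^2$. The decay estimate then forces $\nu\le7/2$. ∎

## 6. Optimality of the exponent

We work on the cylinder $\mathbb R\times\mathbb T$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$, with coordinates $(s,x)$. All coefficients and quasimodes are even in $s$, and we describe them for $s\ge0$.

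### 6.1. Setting and proof of Theorem 1.4

Let $j_0=10^4$. Define
$$s_y=3+3(y-j_0)\ \text{ for }|y-j_0|\le\tfrac13,\qquad s_y=6-\frac1{\log(y/100)}\ \text{ for }y\ge j_0+\tfrac23,$$
and set $s_{j_0-1}=1$.

Choose an even $b\in C^\infty(\mathbb R)$ with $0\le b\le100/j_0$, which vanishes for $|s|\le4$ and for $|s|\ge6$, and which equals $e^{-1/(6-s)}$ on $[s_{j_0+2/3},6)$. Thus
$$b(s_y)=100/y,\qquad y\ge j_0+2/3.$$
Choose also an even $g\in C^\infty(\mathbb R)$ with $\min g=1/26$ and $g=1$ for $|s|\ge1$. The operator
$$P_0=\big(\partial_s^2+g(s)\partial_x^2\big)^2+b(s)\partial_x^4$$
is real, elliptic and formally selfadjoint.

For integers $j\ge j_0-1$, let $O_j=(s_j,s_{j+1})$, and let $O=\bigcup O_j$. We perturb $P_0$ by operators
$$Q=-\partial_x\big(c_1(s,x)\partial_x\,\cdot\,\big)+c_0(s,x).$$
Let $\mathcal X_0$ be the space of those $Q$ whose coefficients are real, smooth, even in $s$, and compactly supported in $\{|s|\in O\}$. Let $\mathcal X$ be its closure for the $C^\infty$ topology on the coefficients. It is a Fréchet space.

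**Proposition 6.1.** *Let $n\ge4$. Let $\mathcal X_n$ be the set of $Q\in\mathcal X$ for which there exist $\mu>n$ and $u\in C_c^\infty((-6,6)\times\mathbb T)$ with*
$$\|(P_0+Q-\mu)u\|<\exp(-\mu^{2/7-1/n})\|u\|.$$
*Then $\mathcal X_n$ is open and dense in $\mathcal X$.*

The proof is given in Section 6.3.

*Proof of Theorem 1.4.* By the Baire theorem, some $Q$ belongs to all the $\mathcal X_n$. Let $y_0$ be the center of $\mathbb D$. For $c>0$ small, the map
$$(s,x)\mapsto y_0+c\sqrt{s+9}\,(\cos x,\sin x)$$
sends $(-8,8)\times\mathbb T$ onto an annulus in $\mathbb D$. Its Jacobian is constant, so it carries $P_0+Q$ to a formally selfadjoint operator $P_1$.

Take real smooth functions with $\vartheta_1^2+\vartheta_2^2=1$, where $\vartheta_1$ has compact support in the annulus and equals $1$ on the image of $\{|s|\le7\}$. Then
$$P=\vartheta_1P_1\vartheta_1+\vartheta_2\Delta^2\vartheta_2$$
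is real, elliptic and formally selfadjoint, and it satisfies (1.4).

Let $A$ be a coercive realization of $P$. By selfadjointness, $C_c^\infty(\Omega)\subset D(A)$. The functions $u_n$ thus contradict (1.3) for $\theta<2/7$. The orthogonal projection $v_n$ of $u_n$ on $E_{\mu_n+1}$ satisfies $\|u_n-v_n\|\le\varepsilon_n$. Hence $\|v_n\|\to1$ and $\|v_n\|_\omega\le\varepsilon_n$, which contradicts (1.2). ∎

### 6.2. Separated solutions

Fix $n$ and set $\epsilon=1/n$.

**The first mode.** For a large integer $k_{j_0-1}$, the operator $-\partial_s^2+k_{j_0-1}^2g$ on $\mathbb R$ has an even positive ground state $f_{j_0-1}$. Its eigenvalue $\lambda^2$ satisfies $\lambda^2\sim k_{j_0-1}^2/26$. We use $\lambda$ as the large parameter and set
$$\mu=\lambda^4,\qquad J=\lfloor\lambda^{4(1-\epsilon)/7}\rfloor.$$
The function $f_{j_0-1}(s)e^{ik_{j_0-1}x}$ solves $(P_0-\mu)w=0$ for $|s|\le4$. After normalization, we have for $s\ge1$
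$$f_{j_0-1}(s)=e_{j_0-1}(s):=e^{-\lambda r_{j_0-1}(s-1)},\qquad r_{j_0-1}=\big(k_{j_0-1}^2/\lambda^2-1\big)^{1/2}\to5.$$

**The next modes.** For $j\ge j_0$, set
$$I_j=[s_{j-1/3},s_{j+1/3}],\qquad I_j'=(s_{j-1/6},s_{j+1/6}),\qquad K_j=[s_{j-1/3},s_{j+4/3}],$$
$$\beta_j=\frac{100}{j-1},\qquad k_j=\lfloor\lambda\beta_j^{-1/4}\rfloor,\qquad\ell_j=\frac1{j\log^2j}.$$
The three intervals have lengths comparable to $\ell_j$. On $K_j$ we have
$$\beta_j-b\asymp j^{-2},\qquad|b'|\lesssim j^{-2}\ell_j^{-1}.\tag{6.1}$$
We define on $K_j$ the rate $r_j$ and the envelope $e_j$ by
$$r_j(s)=\beta_j^{-1/4}\big(1+\sqrt{\beta_j-b(s)}\big)^{1/2},\qquad e_j(s)=e_{j-1}(s_j)\exp\Big(-\lambda\int_{s_j}^sr_j\Big).$$

The frequencies $k_j$ increase with $j$. The key fact is that the rates are nevertheless in the opposite order where two modes overlap.

**Lemma 6.2.** *For $j\ge j_0$ and $\lambda$ large, $r_{j-1}-r_j\gtrsim j^{-3/4}$ on $I_j$.*

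*Proof.* For $j=j_0$, we have $b=0$ on $I_j$ and $r_{j_0}<4$, while $r_{j_0-1}\to5$.

Let $j>j_0$, $s\in I_j$, and $\beta\in[\beta_j,\beta_{j-1}]$. Then $d=\sqrt{\beta-b(s)}$ satisfies $0<d\le16/(j-2)\le\beta/4$. Hence
$$\partial_\beta\log\big(\beta^{-1/4}(1+d)^{1/2}\big)=\frac1{4d(1+d)}-\frac1{4\beta}\ge\frac1{4\beta}.$$
Integration gives $\log(r_{j-1}/r_j)\gtrsim1/j$. As $r_j\asymp j^{1/4}$, the result follows. ∎

Thus $e_{j-1}$ dominates $e_j$ to the left of $s_j$, and $e_j$ dominates to the right. For $j\le J$,
$$|\log(e_{j-1}/e_j)|\gtrsim\lambda j^{-3/4}\ell_j\gtrsim\lambda^{\epsilon/2}\qquad\text{on }I_j\setminus I_j'.\tag{6.2}$$

For $s\ge1$, the operator $P_0-\mu$ acts on the $k$-th Fourier mode as
$$\mathcal L_k=(\partial_s^2-k^2)^2+bk^4-\mu.$$

**Lemma 6.3.** *Let $j_0\le j\le J$ and $k=k_j+O(1)$. For $\lambda$ large, the following hold on $K_j$.*

1. *The equation $\mathcal L_kf=0$ has a real solution with $f\asymp e_j$ and $|f^{(l)}|\le C_lk^le_j$ for all $l$. The constants do not depend on $j$ or $\lambda$.*
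2. *Let $j$ be fixed, and assume $|\phi^{(l)}|\le C_l\lambda^le_j$ for all $l$. Then the solution of $\mathcal L_kf=\phi$ with zero Cauchy data at the right endpoint satisfies $|f^{(l)}|\le C_l'\lambda^{l-3}e_j$.*

*Proof.* Let $d=(\mu/k^4-b)^{1/2}$ and $\rho_\pm=\sqrt{1\pm d}$. We have $\mu/k^4=\beta_j+O(1/(jk))$, and $j/k\to0$ uniformly. By (6.1),
$$d\asymp1/j,\qquad d\le1/2,\qquad|d'|/d\lesssim1/\ell_j,\qquad k\rho_+=\lambda r_j+O(1).$$
Set $v=f''-k^2f$ and
$$Y=\big(f,\ f'/k,\ v/(k^2d),\ v'/(k^3d)\big).$$
The equation $\mathcal L_kf=\phi$ becomes
$$Y_1'=kY_2,\qquad Y_2'=k(Y_1+dY_3),$$
$$Y_3'=kY_4-\frac{d'}dY_3,\qquad Y_4'=k(Y_3+dY_1)-\frac{d'}dY_4+\frac\phi{k^3d}.$$
Introduce
$$y_{1,4}=\rho_+(Y_1+Y_3)\mp(Y_2+Y_4),\qquad y_{2,3}=\rho_-(Y_1-Y_3)\mp(Y_2-Y_4).$$
This change of unknowns and its inverse are smooth in $d\in[0,1/2]$. Let $\tilde e\asymp e_j$ solve $\tilde e'=-k\rho_+\tilde e$. Then $Z=y/\tilde e$ satisfies
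$$Z'=k\operatorname{diag}(0,\ \rho_+-\rho_-,\ \rho_++\rho_-,\ 2\rho_+)Z+\mathcal EZ+O\Big(\frac{|\phi|}{k^3d\,e_j}\Big),$$
where the matrix $\mathcal E$ is real and $O(1/\ell_j)$.

The diagonal entries are nonnegative, and $|K_j|\asymp\ell_j$. Integrating backward from the right endpoint $s_+$, the Gronwall lemma gives
$$\sup_{K_j}|Z|\lesssim|Z(s_+)|+\int_{K_j}\frac{|\phi|}{k^3d\,e_j}.$$
This proves (2) for $l\le3$.

For (1), take $\phi=0$ and $Z(s_+)=(1,0,0,0)$. The last three diagonal entries, multiplied by $k$, are at least $ckd$. The Duhamel formula therefore gives
$$|Z_2|+|Z_3|+|Z_4|\lesssim(kd\ell_j)^{-1}\lesssim\lambda^{-1}j^{7/4}\log^2j\lesssim\lambda^{-\epsilon/2}.$$
Then $Z_1'=\mathcal E_{11}Z_1+O(\lambda^{-\epsilon/2}/\ell_j)$, so that $Z_1\asymp1$. Since
$$f=\frac{y_1+y_4}{4\rho_+}+\frac{y_2+y_3}{4\rho_-},$$
we get $f\asymp e_j$, together with the bounds for $l\le3$.

In both cases, the bounds on higher derivatives follow by differentiating the equation. ∎

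We denote by $f_j$ the solution given by (1) for $k=k_j$.

### 6.3. Proof of Proposition 6.1

Openness is clear. For density, it suffices to approximate an operator $Q\in\mathcal X_0$ whose coefficients are trigonometric polynomials in $x$. Write $Q=\sum Q_j$, with $Q_j$ supported over $O_j$. Only finitely many $Q_j$ are nonzero.

Fix an integer $L$. Below, constants may depend on $Q$, $L$ and $n$, but not on $j$ or $\lambda$.

**Step 1: correction of the modes.** Set $w_j^{(0)}=f_j(s)e^{ik_jx}$. For $j\ge j_0$ and $0\le i<L$, solve
$$(P_0-\mu)w_j^{(i+1)}=-Q_jw_j^{(i)}\quad\text{on }K_j\times\mathbb T,$$
mode by mode, with Lemma 6.3(2). Only frequencies $k_j+O(1)$ occur, and the corrections vanish if $Q_j=0$. As $Q_j$ has order two, induction gives
$$|\partial^\alpha w_j^{(i)}|\le C_\alpha\lambda^{|\alpha|-i}e_j,\qquad1\le i\le L.\tag{6.3}$$
We set $w_j=\sum_{i=0}^Lw_j^{(i)}$. Then $(P_0+Q_j-\mu)w_j=Q_jw_j^{(L)}$.

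For $j=j_0-1$ we proceed in the same way on $[1,4]\times\mathbb T$, where $P_0=\Delta^2$. Here we solve the equations by convolution with the fundamental solution
$$\frac1{4\lambda^2}\Big(\frac{e^{-\nu_-|s|}}{\nu_-}-\frac{e^{-\nu_+|s|}}{\nu_+}\Big),\qquad\nu_\pm=\sqrt{k^2\pm\lambda^2}.$$
Since $\nu_+\ge\nu_-=\lambda r_{j_0-1}+O(1)$, the bounds (6.3) still hold. They also gain a factor $e^{-c\lambda}$ at any fixed distance to the left of $\operatorname{supp}Q$.

Choose $s'\in(1,2)$ to the left of $\operatorname{supp}Q$, and a smooth $\chi_*(s)$ that vanishes near $[0,1]$ and equals $1$ for $s\ge s'$. We set
$$w_{j_0-1}=w_{j_0-1}^{(0)}+\chi_*\sum_{i=1}^Lw_{j_0-1}^{(i)}\quad\text{on }[0,4]\times\mathbb T.$$
The cutoff adds an error supported over $\operatorname{supp}\chi_*'$. This error and its derivatives are $O(e^{-c\lambda}e_{j_0-1})$.

**Step 2: gluing.** For $j_0\le j\le J$, choose $\chi_j\in C_c^\infty(\operatorname{int}K_j)$, equal to $1$ on $[s_{j-1/6},s_{j+7/6}]$, with $|\chi_j^{(l)}|\le C_l\ell_j^{-l}$. Let $\chi_{j_0-1}$ equal $1$ on $[0,7/2]$ and vanish near $[4,+\infty)$. Define
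$$u=\sum_{j=j_0-1}^J\chi_j\operatorname{Re}w_j,$$
extended evenly in $s$. Then $u\in C_c^\infty((-6,6)\times\mathbb T)$. Since $Q$ commutes with functions of $s$,
$$(P_0+Q-\mu)u=\operatorname{Re}\sum_j\Big([P_0,\chi_j]w_j+\chi_j(P_0+Q_j-\mu)w_j+\chi_j(Q-Q_j)w_j\Big).$$

We write this as $R_1+R_2$, where $R_2$ is the part of $\operatorname{Re}[P_0,\chi_J]w_J$ supported over $I_{J+1}$. For $\lambda$ large, $\operatorname{supp}Q$ lies to the left of $I_J$. The function $R_1$ is supported over a compact set $G\subset O$. This set is the union of the $s$-supports of $Q$, $\chi_*'$ and the $\chi_j'$, with the part in $I_{J+1}$ removed.

On $G\cap O_j$ we have $\chi_j=1$. The neighboring modes, where they are present, satisfy
$$e_{j\pm1}\le\exp(-c\lambda^{\epsilon/2})\,e_j.$$
On the supports of the derivatives of the cutoffs, this is (6.2). On the support of $Q$ it follows from Lemma 6.2, because that support stays at a fixed distance from the points $s_i$.

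Using Lemma 6.3, (6.3), and $k_j+\ell_j^{-1}\lesssim\lambda^2$, we obtain over $G\cap O_j$
$$|\partial^\alpha u|\le C_\alpha\lambda^{2|\alpha|}e_j,\qquad|\partial^\alpha R_1|\le C_\alpha\lambda^{2|\alpha|+2-L}e_j.\tag{6.4}$$
On the same set,
$$u=f_j\cos(k_jx)+O(e_j/\lambda),\qquad k_j^{-1}\partial_xu=-f_j\sin(k_jx)+O(e_j/\lambda).$$
As $f_j\asymp e_j$, it follows that
$$|u|+|\partial_xu|\gtrsim e_j.\tag{6.5}$$

**Step 3: absorbing $R_1$ in the operator.** Let $\mathbf u=(u,\partial_xu)$ and $\mathbf r=(-R_1,0)$. Consider the real symmetric matrix
$$\Sigma=\frac{\mathbf r\otimes\mathbf u+\mathbf u\otimes\mathbf r}{|\mathbf u|^2}-\frac{(\mathbf r\cdot\mathbf u)\,\mathbf u\otimes\mathbf u}{|\mathbf u|^4},$$
extended by zero outside $\operatorname{supp}R_1$. It is smooth by (6.5), and $\Sigma\mathbf u=\mathbf r$. Indexing its entries by $0$ and $1$, set
$$Q'v=\Sigma_{00}v+\Sigma_{01}\partial_xv-\partial_x(\Sigma_{01}v+\Sigma_{11}\partial_xv)=-\partial_x(\Sigma_{11}\partial_xv)+(\Sigma_{00}-\partial_x\Sigma_{01})v.$$
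Then $Q'\in\mathcal X_0$ and $Q'u=-R_1$, so that
$$(P_0+Q+Q'-\mu)u=R_2.$$
The matrix $\Sigma$ is linear in $\mathbf r$ and homogeneous of degree $-1$ in $\mathbf u$. By (6.4) and (6.5), the coefficients of $Q'$ satisfy
$$\|Q'\|_{C^l}\le C\lambda^{m_l-L},\tag{6.6}$$
where the exponent $m_l$ depends only on $l$.

**Step 4: size of the remainder.** Integration over $1\le s\le1+1/\lambda$ gives $\|u\|\gtrsim\lambda^{-1/2}$. On the other hand,
$$\|R_2\|\le\lambda^Ce_J(s_J)\le\lambda^C\exp\Big(-c\lambda\sum_{j_0\le j<J}j^{1/4}\ell_j\Big)\le\lambda^C\exp\Big(-\frac{c'\lambda J^{1/4}}{\log^2J}\Big).$$
We have
$$\lambda J^{1/4}\asymp\lambda^{(8-\epsilon)/7}=\mu^{2/7-\epsilon/28}.$$
Since $\epsilon=1/n$, it follows that $Q+Q'\in\mathcal X_n$ for $\lambda$ large.

Given $l$, we choose $L>m_l$ and let $\lambda\to\infty$. By (6.6), $Q'\to0$ in $C^l$. Thus $\mathcal X_n$ is dense. ∎

## References

[AE] J. Apraiz, L. Escauriaza, *Null-control and measurable sets*, ESAIM Control Optim. Calc. Var. 19 (2013), 239–254.

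[BD] C. J. K. Batty, T. Duyckaerts, *Non-uniform stability for bounded semi-groups on Banach spaces*, J. Evol. Equ. 8 (2008), 765–780.

[Ca] D. Cardona, *Spectral inequalities for elliptic pseudo-differential operators on closed manifolds*, arXiv:2209.10690.

[Ch] M. Christ, *On the $\bar\partial$ equation in weighted $L^2$ norms in $\mathbb C^1$*, J. Geom. Anal. 1 (1991), 193–230.

[CJS] F. Colombini, E. Jannelli, S. Spagnolo, *Well-posedness in the Gevrey classes of the Cauchy problem for a non-strictly hyperbolic equation with coefficients depending on time*, Ann. Scuola Norm. Sup. Pisa 10 (1983), 291–312.

[EMZ] L. Escauriaza, S. Montaner, C. Zhang, *Observation from measurable sets for parabolic analytic evolutions and applications*, J. Math. Pures Appl. 104 (2015), 837–867.

[H] L. Hörmander, *On the uniqueness of the Cauchy problem, I, II*, Math. Scand. 6 (1958), 213–225; 7 (1959), 177–190.

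[JL] D. Jerison, G. Lebeau, *Nodal sets of sums of eigenfunctions*, in Harmonic Analysis and Partial Differential Equations, Univ. Chicago Press, 1999, 223–239.

[LR] G. Lebeau, L. Robbiano, *Contrôle exact de l'équation de la chaleur*, Comm. Partial Differential Equations 20 (1995), 335–356.

[LRR] J. Le Rousseau, L. Robbiano, *Spectral inequality and resolvent estimate for the bi-Laplace operator*, J. Eur. Math. Soc. 22 (2020), 1003–1094; arXiv:1509.02098.

[LRZ] J. Le Rousseau, E. W.-B. Zongo, *Stabilization of the damped plate equation under general boundary conditions*, arXiv:2109.01521.

[LZ] G. Lebeau, E. Zuazua, *Null-controllability of a system of linear thermoelasticity*, Arch. Rational Mech. Anal. 141 (1998), 297–329.

[Me] V. Z. Meshkov, *On the possible rate of decay at infinity of solutions of second order partial differential equations*, Math. USSR Sb. 72 (1992), 343–361.

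[Mi] L. Miller, *A direct Lebeau–Robbiano strategy for the observability of heat-like semigroups*, Discrete Contin. Dyn. Syst. Ser. B 14 (2010), 1465–1485.

[MRV] A. Morassi, E. Rosset, S. Vessella, *Sharp three sphere inequality for perturbations of a product of two second order elliptic operators and stability for the Cauchy problem for the anisotropic plate equation*, arXiv:1008.3274.

[Pl] A. Pliś, *A smooth linear elliptic differential equation without any solution in a sphere*, Comm. Pure Appl. Math. 14 (1961), 599–617.

[St] E. M. Stein, *Harmonic Analysis*, Princeton Univ. Press, 1993.

[Wa] K. Watanabe, *A unique continuation theorem for an elliptic operator of two independent variables with non-smooth double characteristics*, Osaka J. Math. 10 (1973), 243–246.

[ZR] E. W.-B. Zongo, L. Robbiano, *Null-controllability for a fourth order parabolic equation under general boundary conditions*, arXiv:2309.02181.
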